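\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\R{\mathbb{R}}
\def\e{\epsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Two-phase Stefan problem in the plane: Breakdown of smoothness only by self-contact or extinction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a smooth interface of the planar two-phase Stefan problem stays smooth until it runs into itself or one of its components shrinks to a point. No smallness, monotonicity, graph or non-degeneracy assumption is made. The main step is a local maximum principle for the turning angle of the interface, which holds however many times the interface winds and needs no lower bound on the heat flux. We also show that star-shaped data can change topology, and that smooth data can produce singularities which last for an interval of time.
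\end{abstract}

\section{Introduction}

Let $u$ be the temperature of a material which melts at $u=0$. Formally $u$ solves
$$
\left\{\begin{array}{lll}
u_t-\Delta u=0&\hbox{ in }&\{u>0\}\cup\{u<0\}\\[4pt]
V=|Du^+|-|Du^-|&\hbox{ on }&\Gamma:=\{u=0\}
\end{array}\right.\leqno(ST2)
$$
where $u^\pm=\max(\pm u,0)$ and $V$ is the outward normal velocity of the positive phase. A \emph{weak solution} is a continuous function $u$ such that
\begin{equation}\label{weak}
\partial_t(u+\chi)=\Delta u\quad\hbox{in the sense of distributions}
\end{equation}
for some $\chi$ with $1_{\{u>0\}}\le\chi\le1_{\{u\ge0\}}$. We write $\Gamma_t=\{u(\cdot,t)=0\}$. A point of $\Gamma$ is \emph{regular} if near it $\Gamma$ is a smoothly moving smooth curve which separates the two phases, $u$ is smooth up to $\Gamma$ from each side with $|Du^\pm|>0$, and (ST2) holds classically. The other points of $\Gamma$ are \emph{singular}.

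Weak solutions exist for all time, whereas classical ones are known to exist for a short time or near equilibrium (see \cite{M}, \cite{PSS}, \cite{HNS}). In this paper we determine how a classical solution in the plane can break down.

For the one-phase problem this is well understood. The time integral of $u$ solves an obstacle problem, singularities occur only where the ice has zero density \cite{C1}, and in dimensions two and three they are absent at almost every time \cite{FRS}. This reduction is lost with two phases. Athanasopoulos, Caffarelli and Salsa \cite{ACS1}--\cite{ACS3} proved that the interface is regular if it is a Lipschitz graph with non-degenerate flux, or if the solution is flat. Choi and Kim \cite{CK} showed that initial interfaces with a small Lipschitz constant are smoothed for a short time. They point out that singularities may appear later through changes of topology, and leave open whether this can happen for star-shaped data. Recently Kriventsov and Weiss \cite{KW} classified the singularities of radial solutions. To our knowledge nothing excludes that the competition between the two phases bends a smooth curve into a corner or a spiral, or makes the flux degenerate.

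Our main result excludes all of this, unless the curve comes close to itself. A Jordan curve is a \emph{$K$-quasicircle} if any two of its points $x,y$ are joined by a subarc of diameter at most $K|x-y|$. Quasicircles may have corners, infinite spirals and infinite length. Given $(x_0,T)\in\Gamma$ and $r_0>0$, consider the following conditions.

\begin{itemize}
\item[(H-a)] Every point of $\Gamma$ in $B_{r_0}(x_0)\times[T-r_0,T)$ is regular.
\item[(H-b)] There is $K$ such that, for each $t\in[T-r_0,T)$, the set $\Gamma_t$ coincides in $B_{r_0}(x_0)$ with a $K$-quasicircle of diameter at least $r_0$.
\end{itemize}

\begin{theorem}[Main Theorem]\label{main}
Let $u$ be a weak solution in an open subset of $\R^2\times\R$, and let $(x_0,T)\in\Gamma$. Then $(x_0,T)$ is regular if and only if (H-a) and (H-b) hold for some $r_0>0$.
\end{theorem}

For $x,y\in\Gamma_t$ let $\ell(x,y)$ be the least diameter of an arc of $\Gamma_t$ joining them, with $\ell=\infty$ if there is no such arc. Put
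$$
\mathcal K(t):=\sup_{x\ne y\in\Gamma_t}\frac{\min(1,\ell(x,y))}{|x-y|}.
$$

\begin{corollary}\label{global}
Let $u$ be a weak solution in $\Omega\times(0,T')$, $\Omega\subset\R^2$, whose interface stays in a compact subset of $\Omega$. Suppose $T\in(0,T')$ is the first time at which $\Gamma$ has a singular point. Then at least one of the following holds.
\begin{itemize}
\item[(a)] (Self-contact) $\limsup_{t\uparrow T}\mathcal K(t)=\infty$.
\item[(b)] (Extinction) A component of $\Gamma_t$ shrinks to a point as $t\uparrow T$.
\end{itemize}
\end{corollary}

The next theorem answers the question of \cite{CK}. It also shows that the almost-every-time regularity of \cite{FRS} fails with two phases.

\begin{theorem}\label{examples}
\begin{itemize}
\item[(a)] Let $n\ge2$. There are $R>0$ and a smooth $u_0\ge-1$ in $B_R\subset\R^n$, equal to $-1$ near $\partial B_R$, such that $u_0$ and $\{u_0>0\}$ are star-shaped with respect to a ball and $Du_0\neq0$ on $\{u_0=0\}$, while for the solution with boundary value $-1$ the set $\{u(\cdot,1)>0\}$ is disconnected.
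\item[(b)] There is a bounded smooth $u_0$ in $\R^2$, with $Du_0\ne0$ on $\{u_0=0\}$, whose solution has a singular point at every time $t\in[1,2]$.
\end{itemize}
\end{theorem}

\begin{remark}\rm
1. Self-contact includes the collision of two arcs and the formation of a cusp. For cusps in the related Hele-Shaw flow see \cite{H}. We do not describe the shape of the contact, and Theorem~\ref{main} is restricted to the plane.

2. In Theorem~\ref{examples}(a) the ball is small compared with $\{u_0>0\}$. The example says nothing about nearly round data.
\end{remark}

Let us describe the proof. Under (H-b) the gradient of $u$ does not vanish near $\Gamma$, so its direction has a real-valued angle $\theta$. This function is continuous across $\Gamma$ and solves a linear parabolic problem with a dynamic boundary condition. Hence $\theta$ obeys a maximum principle even when its oscillation exceeds $\pi$, that is, when $u$ is monotone in no direction. The difficulty is that the coefficients on $\Gamma$ are the fluxes $|Du^\pm|$, which have no uniform bound from above or below. At a given scale there are two kinds of times:
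\begin{itemize}
\item[(a)] The interface is not flat. Then $\theta$ stays away from its extreme values inside both phases. A stationary barrier keeps this gain on the interface, whatever the size of the fluxes.
\item[(b)] The interface is flat. Then it is smoothed shortly afterwards, and for a while the flux is non-degenerate. This lets the gain reach the interface in the first place.
\end{itemize}
Starting from the last flat time we find that $\theta$ has a limit at $(x_0,T)$.

The barrier in (a) descends from the variable-radius sup-convolutions of \cite{C2} and \cite{ACS3}. As in \cite{CK}, we measure time by the flux. The improvement of flatness behind (b) follows the scheme of De Silva, Forcillo and Savin \cite{DFS} for one phase; see \cite{FGJ} for a linearized two-phase problem. We prove it here because we need it uniformly in the size of the flux and in the ratio of the two fluxes.

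Section 2 collects notations and known results. In section 3 we study the temperature under (H-a) and (H-b). Section 4 contains the main step, the estimates for $\theta$. Section 5 treats flat times. Theorem~\ref{main} and Corollary~\ref{global} are proved in section 6, and Theorem~\ref{examples} in section 7.

\section{Preliminary lemmas and notations}

\noindent$\bullet$ $Q_r(x,t):=B_r(x)\times(t-r^2,t]$, $Q_r:=Q_r(0,0)$ and $H:=\Delta-\partial_t$.

\smallskip
\noindent$\bullet$ $d=d(x,t)$ is the distance from $x$ to $\Gamma_t$.

\smallskip
\noindent$\bullet$ At regular points, $a:=|Du^+|$ and $b:=|Du^-|$.

\smallskip
\noindent$\bullet$ $\Gamma_t$ is \emph{$(\eta,r)$-flat} if $\Gamma_t\cap B_{8r}(x_0)$ lies within distance $\eta r$ of a line.

\begin{lemma}\label{known}
\begin{itemize}
\item[(a)] \cite{M}, \cite{CE} A weak solution is caloric where it does not vanish, and $u^\pm$ are subcaloric. The enthalpy $u+\chi$ satisfies the comparison principle. Uniformly bounded weak solutions are locally equicontinuous.
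\item[(b)] \cite{KP} Weak solutions are viscosity solutions: a classical subsolution of (ST2) which lies below $u$ on the parabolic boundary of a cylinder lies below $u$ inside. The same holds for supersolutions.
\item[(c)] \cite{ACS3}, \cite{Ko} Suppose that near a point $\Gamma$ is a graph $x_2=f(x_1,t)$ separating the phases, with $f$ Lipschitz and uniformly $C^{1,\beta}$ in $x_1$. Then the point is regular.
\end{itemize}
\end{lemma}

In (c), Hopf's lemma gives non-degeneracy of both phases. Then \cite{ACS3} shows that the solution is classical and $C^1$, and \cite{Ko} that it is smooth.

\begin{lemma}\label{touch}
Let $g\in C^{2,1}$ satisfy $g=u=0$ and $Dg\ne0$ at $z_1=(x_1,t_1)$. Suppose that near $z_1$, for $t\le t_1$, we have $u>0$ and $u\ge Ag$ in $\{g>0\}$, and $u^-\le B|g|$ in $\{g\le0\}$. Then $g_t\ge(A-B)|Dg|^2$ at $z_1$.
\end{lemma}

\begin{proof}
By Hopf's lemma we may assume $A>0$. If the conclusion fails, it also fails for some $0<A'<A$ and $B'>B\ge0$. Let $\tilde g=g-|x-x_1|^2-\mu(t_1-t)+\mu'$. Multiply $\tilde g+\Lambda\tilde g^2$ by $A'$ where $\tilde g>0$ and by $B'$ where $\tilde g<0$. For large $\Lambda$ and small $\mu>0$ this gives a classical subsolution in a small cylinder. For $\mu'>0$ small enough it lies below $u$ on the parabolic boundary, and it is positive at $z_1$. This contradicts Lemma~\ref{known}(b).
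\end{proof}

\begin{lemma}[\cite{JK}, \cite{GH}]\label{nta}
At scales below its diameter, the two complementary components of a $K$-quasicircle satisfy the corkscrew and Harnack chain conditions, with constants depending only on $K$. A sequence of $K$-quasicircles which meet a fixed ball, and whose diameters tend to infinity, subconverges to a Jordan curve through $\infty$, together with the complementary components.
\end{lemma}

\begin{lemma}[Boundary Harnack inequality, \cite{FGGMN}]\label{bh}
Let $D$ be one of these components, let $0\in\partial D$ and $r\le{\rm diam}\,\partial D$. Let $v_1,v_2$ be caloric in $Q_r\cap(D\times\R)$ and vanish continuously on $\partial D$. Suppose $|v_1|\le1$, $v_2\ge0$, and $v_2\ge1$ at time $-r^2/2$ at a corkscrew point of scale $cr$. Then $|v_1|\le Cv_2$ in $Q_{cr}\cap(D\times\R)$, where $c,C$ depend on $K$.
\end{lemma}

\begin{lemma}\label{expansion}
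Let $\mathcal L$ be $H$ plus lower order terms with coefficients bounded by $1$. Let $Q_1\cap\{x_2>\eta\}\subset G\subset Q_1\cap\{x_2>-\eta\}$. Suppose $|v|\le1$ and $|\mathcal Lv|\le1$ in $G$, and $|v|\le\eta$ on the part of $\partial G$ in the strip $\{|x_2|\le\eta\}$. Then for some $|q|\le C$,
$$
|v-qx_2|\le C(\rho^{3/2}+\eta)\quad\hbox{in }G\cap Q_\rho,\ \rho\le1/2.
$$
If $v$ is harmonic and independent of $t$, then $\rho^{3/2}$ can be replaced by $\rho^2$.
\end{lemma}

\begin{proof}
A barrier in $\{x_2>-\eta\}$ gives $|v|\le C(x_2+2\eta)$ in $G\cap Q_{3/4}$. Hence in $\{x_2>\eta\}$ the function $v$ differs by at most $C\eta$ from a solution of the same equation which vanishes on $\{x_2=\eta\}$. That solution is $C^{1,1/2}$ up to the boundary, and smooth in the harmonic case.
\end{proof}

\begin{lemma}[Distance estimate]\label{slow}
Suppose $\Gamma$ is regular in $B_\rho(x)\times[t,t')$ and $\Gamma_t$ does not meet $B_\rho(x)$. If $\int_t^{t'}\sup_{B_\rho(x)}|u|\,ds<\rho^2/16$, then $u\neq0$ in $B_{\rho/2}(x)\times[t,t']$.
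\end{lemma}

\begin{proof}
Say $u(\cdot,t)<0$ in the ball. For $t''<t'$ let $W=\int_t^{t''}u^+ds$. Then
$$
\Delta W=u^+(\cdot,t'')+\int_t^{t''}a\,\mathcal H^1|_{\Gamma_s}\,ds .
$$
Every point of $\{W>0\}$ has been crossed by the advancing interface, and $a\ge V$. So $\Delta W\ge1$ in $\{W>0\}$ by the area formula. If $W(y)>0$ for some $y\in B_{\rho/2}(x)$, the maximum principle for $W-|\cdot-y|^2/4$ gives $\sup W\ge\rho^2/16$, which is false. Thus $u\le0$ in $B_{\rho/2}(x)\times[t,t')$. Since regular points border on the positive phase, $u$ is negative and caloric there. The strong maximum principle covers the time $t'$.
\end{proof}

\section{Properties of solutions with quasicircle interfaces}

In sections 3, 4 and 6, and in Proposition~\ref{forward}, we assume (H-a) and (H-b). All points are close to $(x_0,T)$, with $t<T$ unless stated otherwise, and all radii are small. The constants $c,C$ may depend on $u$, $K$ and $r_0$. Note that $|u|$ is as small as we like near $(x_0,T)$.

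The sign of $u$ changes across $\Gamma_t$, so the two phases are locally the two sides of the quasicircle. By Lemma~\ref{slow}, $d(x_0,t)\to0$ as $t\uparrow T$. Applying that lemma also to corkscrew balls, we obtain for small $\e$:
\begin{equation}\label{haus}
\begin{gathered}
\hbox{if }\int_t^{t'}\sup_{B_{2r}(x)}|u|\,ds\le\e r^2,\hbox{ then in }B_r(x)\hbox{ each of }\Gamma_t,\Gamma_{t'}\\
\hbox{lies within }C\sqrt\e\,r\hbox{ of the other.}
\end{gathered}
\end{equation}
In particular the interface moves by a small fraction of $r$ during a time $r^2$.

\begin{lemma}[Growth]\label{growth}
There are $0<\alpha<1<N$ with the following property. Let $(x,t)\in\Gamma$ and $M^\pm(r):=\sup_{Q_r(x,t)}u^\pm$. If $y\in B_r(x)$ and $\pm u(y,t)>0$, then with $d=d(y,t)$
$$
c(d/r)^NM^\pm(2r)\le|u(y,t)|\le C(d/r)^\alpha M^\pm(2r),\qquad|u(y,t)|\ge cd^N .
$$
\end{lemma}

\begin{proof}
We treat $u^+$ and write $M=M^+$. It is subcaloric, and by \eqref{haus} it vanishes on a fixed fraction of every cylinder centered on $\Gamma$. This gives H\"older decay at $\Gamma$, and so the upper bound.

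By \eqref{haus}, Harnack chains in space can be run forward in time. Passing through corkscrew points at dyadic scales we get, for $\rho\ge r$,
\begin{equation}\label{chain}
u(y,t)\ge c_\delta(d/\rho)^Nu^+(y',s)
\end{equation}
whenever $(y',s)\in Q_{2\rho}(x,t)$, $d(y',s)\ge\delta\rho$ and $s\le t-\delta^2\rho^2$. Here $N$ depends only on $K$. Fix a small radius $\rho_0$. Corkscrew balls of scale $\rho_0$ stay in their phase up to time $T$, so $u$ is bounded below at their centers. Hence $u(y,t)\ge cd^N$.

As in \cite{FSY}, choose $\rho\in[2r,\rho_0]$ which maximizes $\rho^{-N}M(\rho)$. If $\rho\ge\rho_0/4$, then $M(2r)\le Cr^N$ and we are done. Otherwise $M(4\rho)\le4^NM(\rho)$. By H\"older decay, $M(\rho)$ is attained at distance at least $\delta\rho$ from the interface, where $\delta$ depends only on $K$. By interior estimates, $u\ge M(\rho)/2$ at the same point a time $\delta^2\rho^2$ earlier, after decreasing $\delta$. Now \eqref{chain} gives $u(y,t)\ge c(d/\rho)^NM(\rho)\ge c(d/r)^NM(2r)$.
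\end{proof}

Interior estimates now give
\begin{equation}\label{interior}
d|Du|+d^2|D^2u|+d^2|u_t|+d^3|Du_t|\le C|u| .
\end{equation}

\begin{lemma}[Time derivative]\label{time}
There is $\beta\in(0,1)$ such that $|u_t|\le C|u|d^{\beta-2}$.
\end{lemma}

\begin{proof}
Let $u(y,t)>0$, let $x$ be a point of $\Gamma_t$ nearest to $y$, and put $R=d^{1-\mu}$ and $M=M^+(2R)$. We have $|u|\le CR^\alpha$ in $Q_{2R}(x,t)$. By \eqref{haus} the interface moves at most $CR^{1+\alpha/2}$ in $Q_R(x,t)$. Hence $u^+\le\omega M$ on $(\Gamma_t\cap B_R(x))\times[t-R^2,t]$, where $\omega=CR^{\alpha^2/2}$.

Let $v$ be caloric in the cylinder $(\{u(\cdot,t)>0\}\cap B_R(x))\times(t-R^2,t]$, with boundary values $(u^+-\omega M)^+$. By the exterior corkscrew condition, $u^+/M$ and $v/M$ are H\"older continuous at scale $R$. The maximum principle in the set where both are caloric gives $|u^+-v|\le CR^{\alpha'}M$ for some $\alpha'>0$.

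Since the domain of $v$ is a cylinder, $v_t$ is caloric, vanishes on $\Gamma_t$, and is bounded by $CM/R^2$ in $Q_{R/2}(x,t)$. By Lemma~\ref{growth} and \eqref{interior}, $v\ge cM$ at a corkscrew point throughout the time interval. So Lemma~\ref{bh} gives $|v_t|\le CR^{-2}v$ at $(y,t)$. We apply interior estimates to $u-v$ and use $M\le C(R/d)^Nu(y,t)$ to get
$$
\frac{d^2|u_t|}{u}\le C\Big(\frac dR\Big)^2+CR^{\alpha'}\Big(\frac Rd\Big)^N .
$$
For small $\mu>0$ the right side is at most $Cd^\beta$.
\end{proof}

Consider points $(y_j,t_j)$ and radii $r_j\to0$ with $d(y_j,t_j)\le Cr_j$. Dilate $B_{r_j}(y_j)$ to the unit ball, and divide each of $u^\pm(\cdot,t_j)$ by its value at a corkscrew point. By Lemmas~\ref{nta}, \ref{growth} and \ref{time}, along a subsequence the interfaces converge to a Jordan curve through $\infty$. The two functions converge locally uniformly, and in $C^1$ away from the curve, to positive harmonic functions on its two sides which vanish on it. We call these \emph{blow-up limits}. Each of them is the imaginary part of a conformal map onto the upper half-plane which fixes $\infty$.

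\begin{lemma}[No critical points]\label{gradient}
We have $c|u|/d\le|Du|\le C|u|/d$.
\end{lemma}

\begin{proof}
If the lower bound failed along points with $d\to0$, a blow-up limit with $r_j=d$ would have a critical point. The imaginary part of a conformal map has none.
\end{proof}

Put $\beta_1:=\beta/(2N)$. As in \cite{ACS1}, the solution is almost harmonic at each time.

\begin{corollary}\label{harmonic}
Let $h^\pm$ be harmonic in $B_r(x)\cap\{\pm u(\cdot,t)>0\}$ with boundary values $u^\pm$. Then $(1-\omega)h^\pm\le u^\pm\le(1+\omega)h^\pm$, where $\omega=\sup_{B_r(x)}|u|^{\beta_1}$.
\end{corollary}

\begin{proof}
By the last three lemmas, $\Delta|u|^{1+\beta_1}\ge c|u|^{1+\beta_1}d^{-2}\ge c|u|d^{\beta/2-2}\ge|\Delta u|$ for small $d$. So in each phase $|u|+|u|^{1+\beta_1}$ is subharmonic and $|u|-|u|^{1+\beta_1}$ is superharmonic.
\end{proof}

\section{The turning angle}

By Lemma~\ref{gradient} and (H-a), the field $\mathbf n=Du/|Du|$ is defined and continuous, also across $\Gamma$, in a cylinder $B_{r_1}(x_0)\times[T_1,T)$. Hence $\mathbf n=(\cos\theta,\sin\theta)$ for a continuous real function $\theta$. It is smooth up to $\Gamma$ from each side.

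Let $L=\log|Du|$. In each phase $e^{L+i\theta}=u_{x_1}+iu_{x_2}$ is caloric, and so
\begin{equation}\label{bulk}
H\theta=-2DL\cdot D\theta,\qquad H|Du|=|Du|\,|D\theta|^2 .
\end{equation}
Let $\mathbf e=(-\sin\theta,\cos\theta)$. In the frame $(\mathbf n,\mathbf e)$ we have $|Du|\,DL=(u_{\mathbf{nn}},u_{\mathbf{ne}})$ and $|Du|\,D\theta=(u_{\mathbf{ne}},u_{\mathbf{ee}})$. Since $u_{\mathbf{nn}}+u_{\mathbf{ee}}=u_t$, Lemmas~\ref{time} and \ref{gradient} give
\begin{equation}\label{cr}
|DL|\le|D\theta|+Cd^{\beta-1}.
\end{equation}
Let $\frac D{Dt}$ be the derivative along the normal trajectories of $\Gamma$, which have velocity $-(a-b)\mathbf n$. Then $\frac{D\theta}{Dt}=\partial_{\mathbf e}(a-b)$. On each side $\partial_{\mathbf e}|Du|=u_{\mathbf{ne}}=|Du|\partial_{\mathbf n}\theta$. Therefore
\begin{equation}\label{dynamic}
\frac{D\theta}{Dt}=a\,\partial_+\theta+b\,\partial_-\theta\quad\hbox{on }\Gamma,
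\end{equation}
where $\partial_\pm$ is the inward normal derivative in $\{\pm u>0\}$.

In this section $\psi$ denotes a function of the form ${\rm const}\pm\theta$. It also satisfies \eqref{dynamic} and the first equation of \eqref{bulk}.

\begin{lemma}[Gain inside the phases]\label{gain}
For $\delta,\eta\in(0,1)$ there is $\gamma>0$ such that the following holds for $r\le\gamma^2$. Suppose $\Gamma_t$ meets $\overline B_r(x_0)$ and $\psi(\cdot,t)\ge0$ in $B_{r/\gamma}(x_0)$. Suppose also that $\psi(y,t)<\gamma$ at some $y\in B_r(x_0)$ with $d\ge\delta r$. Then $\Gamma_t$ is $(\eta,r)$-flat, and $\psi\le\eta$ at all points of $B_{4r}(x_0)$ with $d\ge\eta r$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\gamma\to0$ and pass to a blow-up limit. In the phase containing $y$, the function $\psi$ converges to a nonnegative harmonic function with an interior zero. So this limit is zero and the limit temperature has a gradient of constant direction. Hence that phase is a half-plane and the limit interface is a line, say a horizontal one. Both limit temperatures are then linear, and in the other phase $\psi$ converges to a multiple of $2\pi$. It remains to show that this multiple is zero.

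Before the limit, follow the integral curve of $\mathbf n$ through a point of $\Gamma_t\cap\overline B_r(x_0)$. It is simple, because $u$ increases along it. By Lemmas~\ref{growth} and \ref{gradient},
$$
|u|/|Du|\le Cd\le Cr(|u|/M^\pm)^{1/N},\qquad M^\pm=M^\pm(4r).
$$
So the part of the curve where $|u|\le\mu M^\pm$ has length at most $Cr\mu^{1/N}$. Fix a small $\mu$. Beyond that part the convergence is in $C^1$, so the curve runs almost vertically, up on one side and down on the other. Stop it at distance $r$ from the line on both sides. We get a simple arc whose endpoints are its highest and lowest points, with almost vertical tangents there. By Hopf's Umlaufsatz its total turning tends to zero. This turning is the difference of the values of $\theta$ at the two ends.
\end{proof}

The next proposition is the main step of the paper. When $k\equiv0$ it needs no information on the size of $a$ and $b$.

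\begin{proposition}[Gain on the interface]\label{barrier}
For $A\ge1$ there is $\delta>0$ with the following property. Let $0<\gamma\le1/4$ and $t_1<t_2<T$. Suppose that in $B_r(\bar x)\times[t_1,t_2]$
$$
\psi\ge0,\qquad\hbox{and}\qquad\psi\ge\gamma\ \hbox{ wherever }d>\delta r .
$$
Let $k:[t_1,t_2]\to[0,2]$ be $C^1$, with $|k'|\le r^{-2}$, and with $|k'|\le A(a+b)/r$ on $\Gamma$ in this cylinder. Suppose that either $k(t_1)=2$ or $\psi(\cdot,t_1)\ge\gamma$ in $B_r(\bar x)$. Then $\psi\ge\gamma/8$ in $B_{r/2}(\bar x)$ at all times when $k=0$.
\end{proposition}

\begin{proof}
1. Let $\zeta$ be a cutoff supported in $B_{4r}(\bar x)$ and equal to $1$ on $B_{3r}(\bar x)$. Let $p=2/\alpha$, and in the phase $\{\pm u>0\}$ put
$$
M(t):=\Big(r^{-2}\int\zeta\,(u^\pm)^p\,dx\Big)^{1/p}.
$$
At points of $B_r(\bar x)$ with $d\le r$, Lemma~\ref{growth} and \eqref{interior} give
\begin{equation}\label{M}
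c(d/r)^N\le|u|/M\le C,\qquad|M'|\le CM/r^2 .
\end{equation}
Put $\mu=\gamma/4$, $\bar\psi=\min(\psi,1/4)$ and
$$
\Theta:=\bar\psi-\bar\psi^2,\qquad\phi:=\mu\Big(1-\frac{2|x-\bar x|^2}{r^2}-k(t)\Big),\qquad
E:=\frac{A+9}r\,\frac{|u|}{|Du|}\Big(1+\Big(\frac{|u|}M\Big)^{\beta_1}\Big).
$$
The function $Z:=\Theta-\phi-\mu\min(E,1/2)$ is continuous in the closed cylinder. We claim that $Z>0$. This implies $\psi\ge\Theta\ge\phi\ge\mu/2$ in $B_{r/2}(\bar x)$ when $k=0$, as desired.

We have $Z>0$ where $\phi\le-\mu$, and also where $\psi\ge\gamma$, since there $\Theta\ge3\mu$. So $Z>0$ on the parabolic boundary. At a first zero of $Z$ we therefore have $\psi<\gamma$ and $d\le\delta r$. There $E\le C(A+9)\delta<1/2$ if $\delta$ is small, so neither truncation is active.

\smallskip
2. Suppose the zero is not on $\Gamma$. Then $H(|Du|Z)\ge0$ there. By \eqref{bulk},
$$
\frac{H\big(|Du|(\Theta-\phi)\big)}{|Du|}=(\Theta-\phi-2)|D\theta|^2-2DL\cdot D\phi-H\phi .
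$$
Since $\Theta-\phi\le1$, the first term is at most $-|D\theta|^2$. By \eqref{cr} the right side is at most
$$
|D\phi|^2+Cd^{\beta-1}|D\phi|+|H\phi|\le C\mu r^{-2}(d/r)^{\beta-1}.
$$
On the other hand, \eqref{M} and Lemma~\ref{gradient} give, for small $\delta$,
$$
H\Big(\frac{|u|^{1+\beta_1}}{M^{\beta_1}}\Big)=\beta_1\Big(\frac{|u|}M\Big)^{\beta_1}\Big((1+\beta_1)\frac{|Du|^2}{|u|}+|u|\frac{M'}M\Big)\ge\frac{c|Du|}r\Big(\frac dr\Big)^{\beta/2-1}.
$$
Since $H|u|=0$, we obtain
$$
H(|Du|Z)\le\mu|Du|r^{-2}\big[C(d/r)^{\beta-1}-c(d/r)^{\beta/2-1}\big].
$$
This is negative if $\delta$ is small, a contradiction.

\smallskip
3. Suppose the zero is on $\Gamma$. Near it, on both sides, $\Theta-\phi\ge\mu E=\mu(A+9)(1+o(1))d/r$. Since $|D\phi|\le4\mu/r$, this gives $\partial_\pm\Theta\ge\mu(A+5)/r$. By \eqref{dynamic},
$$
\frac D{Dt}(\Theta-\phi)\ge(a+b)\frac{\mu(A+5)}r-|a-b|\frac{4\mu}r-\mu|k'|\ge\frac{\mu(a+b)}r>0 .
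$$
But $Z=\Theta-\phi$ on $\Gamma$, and this quantity was positive at earlier times. This is again a contradiction.
\end{proof}

\begin{corollary}[No winding]\label{bounded}
$\theta$ is bounded near $(x_0,T)$.
\end{corollary}

\begin{proof}
By \eqref{interior} and Lemma~\ref{gradient}, $d|D\theta|+d^2|\theta_t|\le C$. Take $r_2\ll r_1$, and then $t_1$ close to $T$. For $t\in[t_1,T)$, any point of $B_{2r_2}(x_0)$ is joined by a Harnack chain of length $C\log(1/d)$ to a point which stays at a fixed distance from the interface during $[t_1,T)$. Hence
\begin{equation}\label{log}
|\theta|\le C\log(1/d)\quad\hbox{in }B_{2r_2}(x_0)\times[t_1,T).
\end{equation}

Suppose $\theta$ takes a very large value $\Lambda_0$ in $B_{r_2}(x_0)\times[t_1,T)$. We move from point to point as follows. If the current value is $\Lambda$, and $\theta\ge\Lambda+1/64$ somewhere within distance $\Lambda^{-2}$ at a time between $t_1$ and the current time, we move there. The total displacement is at most $C/\Lambda_0$. The process stops, because $\theta$ is bounded on compact time intervals.

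We arrive at $(\bar x,t_2)$ with $\Lambda=\theta(\bar x,t_2)\ge\Lambda_0$, such that $\psi:=\Lambda+1/64-\theta$ is positive in $B_r(\bar x)\times[t_1,t_2]$ for $r=\Lambda^{-2}$. If $\Lambda_0$ is large, then $\psi\ge1/4$ at time $t_1$, and by \eqref{log} also where $d>\delta r$. Proposition~\ref{barrier} with $k\equiv0$ gives $\psi(\bar x,t_2)\ge1/32$, which is false. The lower bound for $\theta$ is proved in the same way.
\end{proof}

\section{Regularization after a flat time}

Until Proposition~\ref{forward}, $u$ is any weak solution and all constants are absolute.

\begin{definition}\rm
Let $z_1=(x_1,t_1)\in\Gamma$. We say that $u$ is \emph{$\e$-planar at $(z_1,r)$} if there are a unit vector $\nu$, an interval $I$ with right endpoint $t_1$, and $p^\pm\in C^1(I)$ with $m:=p^++p^->0$, such that the following holds. First,
$$
\int_Im\,dt=r,\qquad rm\le\e^2,\qquad r^2\big(|(p^+)'|+|(p^-)'|\big)\le\e m .
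$$
Second, put $X=x-x_1-\nu\int_t^{t_1}(p^+-p^-)$ and $y=X\cdot\nu$. Then for $|X|<r$ and $t\in I$,
$$
\pm u>0\ \hbox{ where }\pm y>\e r,\qquad|u-p^\pm y|\le\e rm\ \hbox{ where }\pm u\ge0 .
$$
\end{definition}

\begin{proposition}\label{improve}
There are $\e_0,\varrho>0$ such that, if $u$ is $\e$-planar at $(z_1,r)$ with $\e\le\e_0$, then it is $\e/2$-planar at $(z_1,\varrho r)$. The new data satisfy $|\tilde\nu-\nu|\le C\e$ and $|\tilde p^\pm-p^\pm|\le C\e m$.
\end{proposition}

\begin{proof}
1. \emph{Normalization.} Take $\nu=e_2$, write $(\xi,y)$ for $X/r$, and put
$$
s=-\frac1r\int_t^{t_1}m,\quad U=\frac u{rm},\quad\lambda=rm,\quad\sigma^\pm=\frac{p^\pm}m,\quad\mathcal D=\partial_s+(\sigma^+-\sigma^-)\partial_y .
$$
Then $\sigma^++\sigma^-=1$ and $\sigma^\pm\ge-2\e$, and \eqref{weak} becomes
\begin{equation}\label{scaled}
\mathcal D(\lambda U+\chi)=\Delta U .
\end{equation}
In each phase $\mathcal LU=0$, where $\mathcal Lv:=\Delta v-\mathcal D(\lambda v)$. We call $\int ds/\lambda$ the \emph{parabolic time}. In this time $\mathcal L$ is the heat operator with lower order terms of size $C\e$, and all linear estimates below are taken in parabolic cylinders. Note that $|\mathcal L(\sigma^\pm(y-y_0))|\le C\e(\e+|y-y_0|)$ for any constant $y_0$.

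\smallskip
2. \emph{Decay of oscillation.} Fix $|\bar\xi|\le1/2$ and $-1/2\le\bar s\le0$. We say that $S(\rho,\delta)$ holds if, for some $y_0$, in the set $\{|\xi-\bar\xi|<\rho,\ |y-y_0|<\rho,\ \bar s-\rho<s\le\bar s\}$ we have
$$
U>0\hbox{ for }y>y_0+\delta,\quad U<0\hbox{ for }y<y_0,\quad|U-\sigma^\pm(y-y_0)|\le4\delta\hbox{ where }\pm U\ge0 .
$$
We claim that there are $\mu,\rho_0>0$ such that $S(\rho,\delta)$ implies $S(\mu\rho,(1-\mu)\delta)$ whenever $\rho\le\rho_0$ and $\e\rho\le\delta\le\mu\rho$. Note that $S(\rho_0,2\e)$ holds.

Let $\tau,\eta$ be small constants. We apply the boundary Lipschitz estimate to the differences between $U^\pm$ and the linear functions of slope $\sigma^\pm$ which vanish on $y=y_0$ or on $y=y_0+\delta$. In the set with $\rho$ replaced by $c\eta\rho$ this gives
\begin{equation}\label{trap}
\sigma^\pm(y-y_0-\delta)-\eta\delta\le U\le\sigma^\pm(y-y_0)+\eta\delta\quad\hbox{where }\pm U\ge0 .
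\end{equation}
Translate so that $y_0=\bar\xi=\bar s=0$. Dilate this smaller set to unit size, dividing $\xi,y,s,U$ and $\delta$ by the same factor. Equation \eqref{scaled} keeps its form. If $\mu$ and $\rho_0$ are small, then now $\delta\le\eta$ and $|\mathcal L(\sigma^\pm y)|\le\eta\delta$.

Let $\gamma^\pm(s)$ be the value of $\delta^{-1}(U-\sigma^\pm(y-\delta))$ at $(\xi,y)=(0,\pm1/2)$, taken $1/10$ of a unit of parabolic time before $s$. Put $\gamma=\gamma^++\gamma^-$. By \eqref{trap}, $\gamma^\pm\ge-\eta$ and $\gamma\le1+2\eta$. The symmetry $(U,y)\to(-U,\delta-y)$ replaces $\gamma$ by $1-\gamma$, so we may assume $\int_{-\tau}^0\gamma\ge\tau/2$. With constants $c_1,C_1$ fixed below and an arbitrarily small $\omega>0$, put
$$
k(s)=\int_{-\tau}^s\big(c_1\gamma-C_1(\tau+\eta)\big),\qquad g=y-\delta\big(1+\omega+32c_1\tau\xi^2-k(s)\big).
$$
For small $\tau,\eta$ we have $|k'|\le2c_1$. We show that $U>0$ in $\{g\ge0\}$ for $-\tau\le s\le0$.

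This holds for $s=-\tau$ and for $|\xi|\ge1/4$. Suppose it fails for the first time at $s_1$, at a point of $\{g=0\}$. For $s\le s_1$ consider
$$
Z^+=U-\sigma^+g\ \hbox{ in }\{g>0\},\qquad Z^-=\min(U,0)-\sigma^-g\ \hbox{ in }\{g<0\}.
$$
Both are nonnegative on $\{g=0\}$, and at least $-C(\tau+\eta)\delta$ by \eqref{trap}. Up to a right hand side of size $C(\tau+\eta)\delta$ they are supersolutions, and solutions where $|y|>\delta$. Harnack's inequality, Hopf's lemma and the boundary Lipschitz estimate give, near the contact point,
$$
Z^\pm\ge\delta\big(2c_1\gamma^\pm(s_1)-C(\tau+\eta)\big)|g|
$$
with an absolute constant $c_1>0$. Now $\mathcal Dg=\sigma^+-\sigma^-+\delta k'$ and $|Dg|^2=1+O(\delta^2)$. So Lemma~\ref{touch} gives $k'\ge2c_1\gamma-C(\tau+\eta)$ at $s_1$. This contradicts the definition of $k$ if $C_1$ is large.

For small $\tau,\eta$ we have $k\ge c_1\tau/4$ on $[-\tau/20,0]$. So for these times and $|\xi|\le1/16$ we get $U>0$ for $y>\delta(1-c_1\tau/8)$. Together with \eqref{trap} this proves the claim.

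\smallskip
3. \emph{The limit problem.} It suffices to prove the conclusion for large $j$ along a subsequence of any sequence of solutions with $\e_j\to0$. By iterating step 2, the sets $\{(\xi,y/\e_j,s):U_j=0\}$ subconverge, for $|\xi|\le1/2$ and $s\ge-1/2$, to the graph of a H\"older function $F(\xi,s)$. We have $|F|\le1$ and $F(0,0)=0$.

Put $v_j=(U_j-\sigma_j^\pm y)/\e_j$ in $\{\pm U_j>0\}$, and let $v$ and $\sigma^\pm$ be weak-$*$ limits. The Laplacian of $\sigma_j^+y^+-\sigma_j^-y^-$ is $\mathcal D1_{\{y>0\}}$. Subtract this from \eqref{scaled}, divide by $\e_j$ and use $\lambda\le\e_j^2$. In the limit,
$$
\Delta v=-F_s\,\delta_0(y)-(\sigma^+-\sigma^-)F\,\delta_0'(y).
$$
In each phase $|\mathcal Lv_j|\le C$, and $v_j=-\sigma_j^\pm F+o(1)$ on the interface. By barriers, $v=-\sigma^\pm F$ on $\{y=0\pm\}$. Therefore $w(\xi,y,s):=v(\xi,y,s)+v(\xi,-y,s)$ is bounded and harmonic for $y>0$, with
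$$
w=-F,\qquad w_y=-F_s\qquad\hbox{on }\{y=0\}.
$$
Let $\zeta(\xi)$ be a cutoff equal to $1$ on $[-1/3,1/3]$. Subtracting the Poisson extension of $-\zeta F$ from $w$, we see that $F_s+|\partial_\xi|(\zeta F)$ has bounded $\xi$-derivatives of all orders for $|\xi|\le1/4$. Multiply by a second cutoff. The commutator with $|\partial_\xi|$ is bounded in $L^2$, and is smooth where that cutoff is constant. The Poisson kernel is smooth away from its pole. So Duhamel's formula shows that $F$ and $F_s$ have bounded $\xi$-derivatives of all orders for $|\xi|\le1/8$ and $s\ge-1/4$.

\smallskip
4. \emph{The new data.} Let $q_j^\pm(s)$ be the average of $\pm\varrho^{-1}(v_j+\sigma_j^\pm F)(0,\pm\varrho,\cdot)$ over the $\varrho^2$ units of parabolic time before $s$. We apply Lemma~\ref{expansion} to $v_j+\sigma_j^\pm F$ in each phase. For large $j$ and $s\ge-1/8$ it gives
$$
|q_j^\pm|\le C,\qquad\lambda|\partial_sq_j^\pm|\le C\varrho^{-3/2},\qquad|v_j+\sigma_j^\pm F-q_j^\pm y|\le C\varrho^{3/2}\ \hbox{ in }B_{2\varrho}.
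$$
The weak limit of $q_j^+-q_j^-$ is $\varrho^{-1}(w+F)(0,\varrho,s)=-F_s(0,s)+O(\varrho)$.

Put $\tilde p^\pm=p^\pm+\e_jmq_j^\pm$, and let $\tilde\nu$ be the direction of $(-\e_jF_\xi(0,0),1)$. For $|\xi|,|y|,|s|\le2\varrho$ and large $j$, the new normal coordinate is $\tilde y=y-\e_jF+O(\e_j\varrho^2)$. Hence $\tilde y=O(\e_j\varrho^2)$ on $\Gamma$, and
$$
U_j=(\sigma_j^\pm+\e_jq_j^\pm)\tilde y+O(\e_j\varrho^{3/2})\quad\hbox{where }\pm U_j\ge0 .
$$
Also $(\varrho r)^2|(\tilde p^\pm)'|\le C\varrho^{1/2}\e_jm$. It remains to fix $\varrho$ so that $C\varrho^{1/2}$ is small.
\end{proof}

\begin{corollary}\label{reg}
There is $\e_1>0$ such that, if $u$ is $\e_1$-planar at $(z_1,r)$, then $z_1$ is regular and $a+b\ge m(t_1)/2$ at $z_1$.
\end{corollary}

\begin{proof}
By continuity of $u$ the defining inequalities extend slightly past $t_1$, in a slightly smaller ball and with $2\e_1$. So $u$ is $C\e_1$-planar at $(z,r/2)$ for all $z\in\Gamma$ near $z_1$. We iterate Proposition~\ref{improve} at each such $z$. The normals converge geometrically, and the successive functions $m$ stay within a factor $1\pm C\e_1$ of the first one. Hence $\Gamma$ is a graph separating the phases, which is $C^{1,\beta}$ in space and Lipschitz in time. Lemma~\ref{known}(c) applies, and $a,b$ are the limits of the slopes $p^\pm$.
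\end{proof}

We now assume (H-a) and (H-b) again, and put
$$
m_r(t):=\frac1r\sup_{B_{8r}(x_0)}|u(\cdot,t)| .
$$

\begin{proposition}\label{forward}
Let $\kappa$ be small, and let $r$ be small depending on $\kappa$. Let $t_1<t_2\le T$ and $\int_{t_1}^{t_2}m_r\,dt\le\kappa r$. Suppose $\Gamma_{t_1}$ meets $\overline B_r(x_0)$ and is $(\kappa^2,r)$-flat. Then, with constants independent of $\kappa$:
\begin{itemize}
\item[(a)] There is $P\in B_{2r}(x_0)$ such that for $t_1\le t<t_2$ we have $d(P,t)\ge\sqrt\kappa\,r/2$, and the oscillation of $\theta(P,\cdot)$ on this interval is at most $C\sqrt\kappa$.
\item[(b)] If $(x,t)\in\Gamma$, $x\in B_r(x_0)$, $t_1<t\le t_2$ and $\int_{t_1}^tm_r\ge\kappa r/2$, then $(x,t)$ is regular and $a+b\ge c\,m_r(t)$ there.
\end{itemize}
\end{proposition}

\begin{proof}
We measure lengths in units of $r$ and put $s=r^{-1}\int_{t_1}^tm_r\le\kappa$. Let the line be $\{x_2=0\}$, with the origin at its point nearest to $x_0$. By the corkscrew condition the phases lie on opposite sides, say the positive one above. By Corollary~\ref{harmonic}, at each time $u^\pm$ can be replaced by harmonic functions. The relative error tends to zero with $r$, and we absorb it into the errors below. Put $M^\pm(t)=\sup_{B_8(x_0)}u^\pm$, so that $\max M^\pm=m_r$ in these units.

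\smallskip
1. By \eqref{haus}, $\Gamma_t\cap B_6$ stays within $C\sqrt\kappa$ of the line. For $|z|\le4$ consider the parabolas $\pm x_2=2\kappa^2+(x_1-z)^2+C_0s$. At a first contact of $\Gamma$ with one of them, the boundary Lipschitz estimate bounds the flux of the advancing phase by $Cm_r$. For large $C_0$ this is too slow for contact. So $|x_2|\le C\kappa$ on $\Gamma_t\cap B_4$.

\smallskip
2. Fix $|z|\le1$. Put $\ell=\sqrt\kappa$, $\xi=x_1-z$ and $p^\pm(t)=|u((z,\pm\ell),t)|/\ell$. By Lemma~\ref{expansion},
\begin{equation}\label{lin}
|u-p^\pm x_2|\le C\kappa M^\pm\quad\hbox{in }B_{4\ell}((z,0))\cap\{\pm u\ge0\}.
\end{equation}
Lemma~\ref{growth} and Hopf's lemma give $cM^\pm\le p^\pm\le CM^\pm$. Interior estimates then show that $Du((z,\ell),t)$ makes an angle at most $C\ell$ with $e_2$. This proves (a), with $P=(0,\ell)$.

\smallskip
3. Let $f(t)$ be the position of the line which starts at $x_2=0$ and moves downward with speed $p^+-p^-$. Thus $|f|\le C\kappa$. We claim that
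\begin{equation}\label{parabola}
|x_2-f(t)|<2\kappa^2+C_1\xi^2+C_2\ell s\quad\hbox{on }\Gamma_t\cap B_4 .
\end{equation}
This holds at $t_1$. By step 1 it holds for $|\xi|\ge\ell$ if $C_1$ is large. Suppose $\Gamma$ first touches the upper parabola. In $B_{4\ell}((z,0))$ this parabola is within $C\kappa$ of the line. We apply the boundary Lipschitz estimate at scale $\ell$ on both of its sides. By \eqref{lin}, at the contact point $a\ge p^+-C\ell m_r$ and $b\le p^-+C\ell m_r$. So $\Gamma$ moves downward there with speed at least $p^+-p^--C\ell m_r$. The parabola moves downward with speed $p^+-p^--C_2\ell m_r$. For large $C_2$ a first contact is therefore impossible. The lower parabola is symmetric.

\smallskip
4. Put $y=x_2-f(t)$. By \eqref{lin} and \eqref{parabola}, on the boundary of $\{|\xi|<\ell,\ |y|<\ell,\ \pm u>0\}$ we have
$$
|u-p^\pm y|\le Cm_r\big(\kappa^{3/2}+\xi^2-y^2\pm4\ell y\big).
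$$
The right side is harmonic, so the inequality holds inside. Thus $|u-p^\pm y|\le C\kappa^{3/2}m_r$ for $|\xi|,|y|\le\kappa$, and $|y|\le C\kappa^{3/2}$ on $\Gamma$ in that range. These bounds extend to $t=T$ by continuity.

Let $(x,t)$ be as in (b), take $z=x_1$, and return to the original units. Since $p^++p^-\ge cm_r$, an interval $I$ for the radius $c\kappa r$ fits into $[t_1,t]$. The conditions on $rm$ and on $(p^\pm)'$ hold for small $r$, by the continuity of $u$ and Lemma~\ref{time}. Hence $u$ is $C\sqrt\kappa$-planar at $((x,t),c\kappa r)$. Corollary~\ref{reg} gives (b).
\end{proof}

\section{Decomposition of the time interval}

\noindent{\it Proof of Theorem~\ref{main}.} Near a regular point the curves $\Gamma_t$ are uniformly Lipschitz graphs, so (H-a) and (H-b) hold. We prove the converse.

\smallskip
1. By (H-a) and Lemma~\ref{gradient}, on any compact time interval before $T$ we have $m_r\ge c>0$ uniformly in $r$. So, given $\kappa$, for small $r$ there is a time $t_\kappa$ with
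$$
\int_{t_\kappa}^Tm_r\,dt=\kappa r,
$$
and $t_\kappa\to T$ as $r\to0$. By Lemma~\ref{slow}, $\Gamma_t$ meets $B_r(x_0)$ for all $t\in[t_\kappa,T)$ if $\kappa$ is small.

Let $\theta^*$ and $\theta_*$ be the upper and lower limits of $\theta$ as $(x,t)\to(x_0,T)$ with $t<T$. They are finite by Corollary~\ref{bounded}. In steps 2--4 we show that they are equal.

\smallskip
2. Suppose $\theta^*>\theta_*$. We choose the constants in the following order.
\begin{itemize}
\item $\kappa$ is so small that Proposition~\ref{forward} applies and $C\sqrt\kappa+2\kappa^2<\theta^*-\theta_*$, with $C$ from its part (a).
\item $A$ is a large multiple of $1/\kappa$, and $\delta$ is given by Proposition~\ref{barrier}.
\item $\gamma\le1/4$ is given by Lemma~\ref{gain} for $\delta/2$ and $\eta=\kappa^2$.
\item $t_0<T$ and a ball about $x_0$ are such that
$$
\psi^*:=\theta^*+\gamma/16-\theta,\qquad\psi_*:=\theta-\theta_*+\gamma/16
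$$
are nonnegative in this ball for $t_0\le t<T$.
\item $r$ is small. In particular $t_\kappa>t_0$, and the smooth curve $\Gamma_{t_0}$ either misses $B_r(x_0)$ or is $(\kappa^2,r)$-flat.
\end{itemize}
We say that $\psi\in\{\psi^*,\psi_*\}$ \emph{has a gain at time $t$} if $\psi(\cdot,t)\ge\gamma$ at all points of $B_r(x_0)$ with $d>\delta r/2$.

\smallskip
3. One of $\psi^*,\psi_*$ has a gain at every $t\in[t_\kappa,T)$. Suppose instead that $\psi^*$ has none at $t'$ and $\psi_*$ has none at $t''$. By Lemma~\ref{gain} the interface is $(\kappa^2,r)$-flat at both times. Let $P$ be given by Proposition~\ref{forward}(a), starting from the earlier of them. By Lemma~\ref{gain} again,
$$
\theta(P,t')\ge\theta^*-\kappa^2,\qquad\theta(P,t'')\le\theta_*+\kappa^2 .
$$
These two values differ by at most $C\sqrt\kappa$, against the choice of $\kappa$. Let $\psi$ be the function which has the gain.

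\smallskip
4. Let $t_1$ be the last time in $[t_0,t_\kappa]$ at which $\Gamma_t$ either misses $B_r(x_0)$ or is $(\kappa^2,r)$-flat. It exists, since both conditions are closed and one of them holds at $t_0$. By Lemma~\ref{gain}, $\psi$ has a gain on $(t_1,t_\kappa]$. By step 3 and continuity it has a gain on all of $[t_1,T)$. We apply Proposition~\ref{barrier} in the ball $B_{r/2}(x_0)$.

If $\Gamma_{t_1}$ misses $B_r(x_0)$, then $\psi(\cdot,t_1)\ge\gamma$ in $B_{r/2}(x_0)$, and we take $k\equiv0$.

Otherwise $\Gamma_{t_1}$ is flat. Put $s(t)=r^{-1}\int_{t_1}^tm_r$, so that $s(T)\ge\kappa$. Let $k$ be a smooth function of $s$ which equals $2$ for $s\le\kappa/2$ and $0$ for $s\ge3\kappa/4$, with $|k'(t)|\le Cm_r/(\kappa r)$. Where $k'\ne0$, Proposition~\ref{forward}(b) gives $a+b\ge cm_r$. So $|k'|\le A(a+b)/r$. Also $|k'|\le r^{-2}$, because $rm_r$ is small.

In both cases $\psi\ge\gamma/8$ in $B_{r/4}(x_0)$ for all $t$ close to $T$. But the lower limit of $\psi$ at $(x_0,T)$ is $\gamma/16$. This contradiction shows that $\theta^*=\theta_*$.

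\smallskip
5. Thus the direction of $Du$ converges at $(x_0,T)$. Fix $\kappa$ as in Proposition~\ref{forward}. For small $r$, the set $\Gamma_{t_\kappa}\cap B_{8r}(x_0)$ lies on a graph with arbitrarily small Lipschitz constant, so $\Gamma_{t_\kappa}$ is $(\kappa^2,r)$-flat. Proposition~\ref{forward}(b), with $t_1=t_\kappa$ and $t_2=T$, shows that $(x_0,T)$ is regular.\hfill$\Box$

\bigskip
\noindent{\it Proof of Corollary~\ref{global}.} For $t<T$ the interface consists of finitely many smoothly moving closed curves. Suppose $\mathcal K(t)\le K$ near $T$. Then distinct curves stay at distance at least $1/K$, and each is a quasicircle with a uniform constant. If their diameters are bounded below, (H-a) and (H-b) hold at every point of $\Gamma_T$, which contradicts Theorem~\ref{main}.

So the diameter of one curve tends to zero along times $t_j\uparrow T$. By Lemma~\ref{slow}, $\Gamma_t$ stays within $C\sqrt{T-t_j}$ of $\Gamma_{t_j}$ for $t_j\le t<T$. Since the other curves are at distance at least $1/K$, this curve shrinks to a point.\hfill$\Box$

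\section{Star-shaped data and persistent singularities}

We use the comparison principle also for bounded solutions in unbounded domains. It follows there from the usual $L^1$ estimate with an exponentially decaying weight.

\medskip
\noindent{\it Proof of Theorem~\ref{examples}(a).} 1. There is $\Lambda$ with the following property. Let $|u|\le1$ be a weak solution in $B_\Lambda(y)\times(0,2)$, whose initial temperature equals a constant $\sigma\in\{1,-1\}$ outside a set of measure $1/\Lambda$. Then $\sigma u(y,1)>0$. Indeed, otherwise equicontinuity would give, as $\Lambda\to\infty$, a bounded weak solution in $\R^n$ with initial temperature $\sigma$ and $\sigma u(0,1)\le0$. By uniqueness this solution is constant, a contradiction.

\smallskip
2. Let $G$ be a positive $1$-homogeneous function, smooth away from the origin, such that for some $Y$
$$
B_\Lambda(\pm Ye_1)\subset\{G<1/2\},\qquad|\{G<2\}\cap\{|x_1|<\Lambda\}|<1/\Lambda .
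$$
It suffices to take for $\{G<1\}$ a smoothed, long and thin double cone about the $x_1$-axis, joined by a tiny ball at the origin. Put $u_0=\varphi(G)$, where $\varphi$ is smooth and nonincreasing, with $\varphi=1$ on $[0,1/2]$, $\varphi=-1$ on $[2,\infty)$, $\varphi(1)=0$ and $\varphi'(1)<0$. Since $x\cdot DG=G$ and $DG$ is bounded, $(x-z)\cdot Du_0\le0$ for all $z$ in a small ball about the origin. So $u_0$ and $\{u_0>0\}$ are star-shaped with respect to that ball.

Take $R$ so large that $\{G\le2\}\subset B_R$. By step 1, $u(\pm Ye_1,1)>0$. The solution in $\R^n$ with data $u_0$ lies above $u$, and by step 1 it is negative on $\{x_1=0\}$ at time $1$. So this hyperplane separates $\{u(\cdot,1)>0\}$.\hfill$\Box$

\medskip
\noindent{\it Proof of Theorem~\ref{examples}(b).} 1. Let $P=(0,2)$, $\rho=|x-P|$ and $R(t)=\min(1+t,2)$. For $0\le t\le2$ put
$$
\phi=S e^{-\Lambda't}\big(e^{-\Lambda\rho^2/R^2}-e^{-\Lambda}\big)\ \hbox{ for }\rho\le R,\qquad\phi=-2\big(1-e^{-\Lambda(\rho-R)}\big)\ \hbox{ for }\rho\ge R .
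$$
Choose $\Lambda$, then $\Lambda'$, then $S$ large. Then $\phi$ is subcaloric in both phases, and $|D\phi^+|-|D\phi^-|\ge1\ge R'$ on its interface. So it is a subsolution. Also $\phi\le S$, and $\phi(\cdot,0)\le-1$ for $\rho\ge3/2$.

Next let $Y=4S+2$ and $P'=(3Y,0)$, and put
$$
\tilde\phi=2S\Big(1-\exp\big(-(|x-P'|-Y+2St)^+\big)\Big).
$$
With enthalpy $\tilde\phi+1_{\{\tilde\phi>0\}}$ this is a supersolution for $0\le t\le2$. Moreover $\tilde\phi(\cdot,0)>S$ outside $B_{Y+1}(P')$.

\smallskip
2. Choose a smooth $u_0$, odd in $x_2$, with $Du_0\ne0$ on its zero set. In the upper half-plane we require $-1\le u_0\le S$, with $u_0<0$ below a graph $x_2=h(x_1)>0$ and $u_0>0$ above it. We arrange that $u_0=S$ in $B_1(P)$, that $h<1/2$ for $|x_1|\le2$, and that $h>Y+1$ for $|x_1-3Y|\le Y+1$.

By uniqueness $u$ is odd in $x_2$, so the $x_1$-axis lies in $\Gamma_t$ for every $t$. By comparison in the upper half-plane, $u\ge\phi$ there, and the enthalpy of $u$ is at most that of $\tilde\phi$. Hence for $t\in[1,2]$ we have $u>0$ in $B_2(P)$, which is tangent to the axis at the origin. In the upper half of $B_2(P')$ we have $\chi=0$ up to time $2$, so $u$ is caloric and negative there.

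\smallskip
3. Fix $t\in[1,2]$. Near a regular point of the axis, $\Gamma_t$ coincides with the axis, so the sign of $u$ just above the axis is locally constant. This sign is positive at the origin and negative at $P'$. Therefore the segment between them contains a singular point.\hfill$\Box$

\begin{thebibliography}{FGGMN}
\bibitem[ACS1]{ACS1} I. Athanasopoulos, L. Caffarelli and S. Salsa, Caloric functions in Lipschitz domains and the regularity of solutions to phase transition problems, \emph{Ann. of Math.} {\bf143} (1996), 413--434.
\bibitem[ACS2]{ACS2} I. Athanasopoulos, L. Caffarelli and S. Salsa, Phase transition problems of parabolic type: flat free boundaries are smooth, \emph{Comm. Pure Appl. Math.} {\bf51} (1998), 77--112.
\bibitem[ACS3]{ACS3} I. Athanasopoulos, L. Caffarelli and S. Salsa, Regularity of the free boundary in parabolic phase-transition problems, \emph{Acta Math.} {\bf176} (1996), 245--282.
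\bibitem[C1]{C1} L. Caffarelli, The regularity of free boundaries in higher dimensions, \emph{Acta Math.} {\bf139} (1977), 155--184.
\bibitem[C2]{C2} L. Caffarelli, A Harnack inequality approach to the regularity of free boundaries, Part I, \emph{Rev. Mat. Iberoamericana} {\bf3} (1987), 139--162.
\bibitem[CE]{CE} L. Caffarelli and L. C. Evans, Continuity of the temperature in the two-phase Stefan problem, \emph{Arch. Rational Mech. Anal.} {\bf81} (1983), 199--220.
\bibitem[CK]{CK} S. Choi and I. Kim, The two-phase Stefan problem: regularization near Lipschitz initial data by phase dynamics, \emph{Anal. PDE} {\bf5} (2012), 1063--1103; arXiv:1012.1277.
\bibitem[DFS]{DFS} D. De Silva, N. Forcillo and O. Savin, Perturbative estimates for the one-phase Stefan problem, \emph{Calc. Var. PDE} {\bf60} (2021); arXiv:2007.08611.
\bibitem[FGGMN]{FGGMN} M. Frentz, N. Garofalo, E. G\"otmark, I. Munive and K. Nystr\"om, Non-divergence form parabolic equations associated with non-commuting vector fields: boundary behavior of nonnegative solutions, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} {\bf11} (2012), 437--474.
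\bibitem[FGJ]{FGJ} F. Ferrari, D. Giovagnoli and D. Jesus, A transmission problem arising from the two-phase Stefan problem, arXiv:2608.24734.
\bibitem[FRS]{FRS} A. Figalli, X. Ros-Oton and J. Serra, The singular set in the Stefan problem, \emph{J. Amer. Math. Soc.} {\bf37} (2024), 305--389.
\bibitem[FSY]{FSY} E. Fabes, M. Safonov and Y. Yuan, Behavior near the boundary of positive solutions of second order parabolic equations II, \emph{Trans. Amer. Math. Soc.} {\bf351} (1999), 4947--4961.
\bibitem[GH]{GH} F. Gehring and K. Hag, \emph{The Ubiquitous Quasidisk}, Amer. Math. Soc., 2012.
\bibitem[H]{H} S. Howison, Cusp development in Hele-Shaw flow with a free surface, \emph{SIAM J. Appl. Math.} {\bf46} (1986), 20--26.
\bibitem[HNS]{HNS} M. Had\v zi\'c, G. Navarro and S. Shkoller, Local well-posedness and global stability of the two-phase Stefan problem, \emph{SIAM J. Math. Anal.} {\bf49} (2017), 4942--5006.
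\bibitem[JK]{JK} D. Jerison and C. Kenig, Boundary behavior of harmonic functions in non-tangentially accessible domains, \emph{Adv. Math.} {\bf46} (1982), 80--147.
\bibitem[Ko]{Ko} H. Koch, Classical solutions to phase transition problems are smooth, \emph{Comm. PDE} {\bf23} (1998), 389--437.
\bibitem[KP]{KP} I. Kim and N. Po\v z\'ar, Viscosity solutions for the two-phase Stefan problem, \emph{Comm. PDE} {\bf36} (2011), 42--66.
\bibitem[KW]{KW} D. Kriventsov and G. S. Weiss, A complete classification of singularities for radial solutions of the Stefan problem, arXiv:2610.05434.
\bibitem[M]{M} A. M. Meirmanov, \emph{The Stefan Problem}, de Gruyter, 1992.
\bibitem[PSS]{PSS} J. Pr\"uss, J. Saal and G. Simonett, Existence of analytic solutions for the classical Stefan problem, \emph{Math. Ann.} {\bf338} (2007), 703--755.
\end{thebibliography}
\end{document}
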